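\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}{Lemma}[section]
\newtheorem{Sl}{Corollary}[section]
\newtheorem{Zam}{Remark}[section]
\newtheorem{Hyp}{Conjecture}[section]
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathfrak{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ez}{\epsilon_0}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}
\renewcommand{\le}{\leqslant}\renewcommand{\ge}{\geqslant}

\begin{document}
\title{An explicit bound for the exceptional set in Zaremba's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Zaremba conjectured that each positive integer is the denominator of a continued fraction with partial quotients at most $5$. Frolenkov and Kan proved this for a positive proportion of integers, and did the same for every alphabet of Hausdorff dimension $\delta>5/6$. We prove that if $\delta>3/4$, then only $O(N^{5/2-2\delta+\varepsilon})$ admissible integers up to $N$ fail to be denominators. In particular Zaremba's conjecture has $O(N^{0.827})$ exceptions up to $N$, and $O(N^{0.923})$ exceptions if $5$ is replaced by $4$.
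\end{abstract}
\tableofcontents

\part{Introduction}
\section{Historical background}
Let $\A$ be a finite set of positive integers, called an alphabet. We write $\D_\A$ for the set of denominators of the reduced fractions
$$[d_1,\ldots,d_k]=\cfrac1{d_1+\cfrac1{\ddots+\cfrac1{d_k}}},\qquad d_1,\ldots,d_k\in\A,$$
and put $\D_\A(N)=\D_\A\cap[1,N]$. Let $\delta_\A$ be the Hausdorff dimension of the set of infinite continued fractions over $\A$. For $\A=\{1,\ldots,A\}$ we write $\D_A$ and $\delta_A$.

\begin{Hyp}[Zaremba \cite{Z}]
Every positive integer belongs to $\D_5$.
\end{Hyp}

An integer is called \emph{admissible} if, for each $q$, it is congruent modulo $q$ to an element of $\D_\A$. Bourgain and Kontorovich \cite{BK} showed that $\D_\A$ contains almost all admissible integers when $\delta_\A>307/312$, which covers $A=50$. Our starting point is the following result, which covers $A=5$.

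\begin{Th}[Frolenkov and Kan {\cite[Theorem 2.1]{FK}}]\label{FK}
If $\delta_\A>5/6$, then $\#\D_\A(N)\gg N$.
\end{Th}

Both its hypothesis and its conclusion have since been improved. Kan obtained a positive proportion for $A=4$ in \cite{K4}, and for $\delta_\A>0.7748\ldots$ in \cite{K21}. Huang \cite{Hu} obtained almost all admissible integers for $\delta_\A>5/6$. The counting theorem of Magee, Oh and Winter \cite{MOW} reduces the number of exceptions to $O(N^{1-c})$, with an unspecified $c>0$ which comes from expansion in $SL_2(\Z/q\Z)$. Recent preprints of Shkredov \cite{Sh} and Zhang \cite{Zh} show that $\D_A$ contains every positive integer when $A$ is very large. They do not apply to $A=5$.

\section{Statement of the main result}
\begin{Th}\label{main}
Let $\delta=\delta_\A>3/4$. Then $\#\D_\A(N)\gg N$, and for every $\varepsilon>0$
\begin{equation}\label{exc}
\#\{n\le N:\ n\text{ is admissible},\ n\notin\D_\A\}\ll_{\A,\varepsilon}N^{5/2-2\delta+\varepsilon}.
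\end{equation}
The same bound holds for the number of admissible $n\le N$ which are the denominator of fewer than $n^{2\delta-1-\varepsilon}$ continued fractions over $\A$.
\end{Th}

If $\A$ contains two consecutive integers, every integer is admissible (see \S\ref{s-words}). Since $\delta_4=0.7889\ldots$ and $\delta_5=0.8368\ldots$ by \cite{J,PV}, we get the following.

\begin{Sl}
One has
$$\#\D_5(N)=N+O(N^{0.827}),\qquad \#\D_4(N)=N+O(N^{0.923}).$$
\end{Sl}

\begin{Zam}
It follows that $\D_5$ contains almost all elements of an arbitrary subset of $[1,N]$ of size at least $N^{0.83}$. This applies to every interval or arithmetic progression with that many terms, and to the numbers $\lfloor m^c\rfloor$ with $1<c\le1.2$.
\end{Zam}

\begin{Zam}
The theorem does not reach the conjectural range $\delta>1/2$. In particular it does not apply to $A=3$, for which $\delta_3=0.7056\ldots$. We do not claim that the exponent in \eqref{exc} is sharp.
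\end{Zam}

\section{Notation}
Throughout, $3/4<\delta<1$, $A=\max\A$ and
$$\sigma=2\delta-3/2.$$
We fix a small $\eta>0$ and put $\ez=\eta^2$. The letter $\varepsilon$ denotes an arbitrarily small positive number. Constants in $\ll$ may depend on $\A$, $\eta$ and $\varepsilon$, but constants in exponents $O(\eta)$, $O(\ez)$ are absolute. We write $X\lesssim Y$ for $X\ll N^{O(\eta)}Y$.

For a $2\times2$ matrix or a plane vector, $\|\cdot\|$ is the largest absolute value of an entry. The norm in a Hilbert space is $|\cdot|$, and the operator norm is $\|\cdot\|_{\rm op}$. The symbol $\E$ denotes the average over a finite set, $e(x)=e^{2\pi ix}$, and $\sum_a^*$ runs over reduced residues modulo $q$. We write $q\sim Q$ for $Q\le q<2Q$.

Let $G=SL_2(\Z)$, and let $G(q)$ be the kernel of reduction modulo $q$. All representations of $G$ below are unitary, finite-dimensional and trivial on some $G(q)$. The least such $q$ is the \emph{level}.

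\part{Preparation for estimating exponential sums}
\section{Continuants and matrices}\label{s-words}
A \emph{word} is a product
$$g=\begin{pmatrix}a&b\\c&d\end{pmatrix}=\begin{pmatrix}0&1\\1&d_1\end{pmatrix}\cdots\begin{pmatrix}0&1\\1&d_k\end{pmatrix},\qquad d_i\in\A .$$
Then $\|g\|=d$, $x_g:=b/d=[d_1,\ldots,d_k]$ and $y_g:=c/d=[d_k,\ldots,d_1]$. Thus $\D_\A$ is the set of norms of words. Transposition reverses a word. Let $\Gamma\subset G$ be the set of words of even length, and let $\Gamma(X)=\{g\in\Gamma:\|g\|\le X\}$. An element of $\Gamma$ is determined by $y_g\in(0,1)$.

For $x\in[0,1]$ put $j_g(x)=cx+d$ and $gx=(ax+b)/(cx+d)$. For words $g,h$ one has
\begin{equation}\label{mult}
j_{gh}(x)=j_g(hx)j_h(x),\qquad \|g\|\|h\|\le\|gh\|=j_g(x_h)\|h\|\le2\|g\|\|h\| .
\end{equation}
For distinct words of equal length the intervals $g[0,1]\subset[0,1]$ have disjoint interiors.

The residues of words modulo $q$ form a finite semigroup of invertible matrices, hence a group. If $\A$ contains two consecutive integers, this group contains $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and its transpose, and so all of $SL_2(\Z/q\Z)$. In that case every integer is admissible.

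We use Hensley's theorem that the number of words of norm at most $X$ is $\asymp X^{2\delta}$ for large $X$. See \cite{He}, and \cite[Theorem 6.1]{FK} for general alphabets. The next lemma is a discrete analogue of the classical estimate for Harish-Chandra's spherical function.

\begin{Le}\label{HC}
For $X\ge2$, a nonzero row vector $\ell\in\rr^2$ and either choice of sign,
$$\sum_{g\in\Gamma(X)}\|\ell g^{\pm1}\|^{-\delta}\le\Lambda(X)\|\ell\|^{-\delta},\qquad \Lambda(X)=C_\A X^\delta\log X .$$
The same holds with a nonzero matrix in place of $\ell$.
\end{Le}
\begin{proof}
Consider the words with $Y<\|g\|\le2Y$ for which $x_g$ lies in a given interval of length $r\in[Y^{-2},1]$. Write $g=g_1g_2$, where $g_1$ is the shortest prefix of norm at least $r^{-1/2}$. Then $\|g_1\|\ll r^{-1/2}$ and $|x_{g_1}-x_g|\le r$, which leaves $O(1)$ choices for $g_1$. As $\|g_2\|\le2Yr^{1/2}$, there are $O((Y^2r)^\delta)$ such words.

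Let $\|\ell\|=1$. We have $\|\ell g\|\gg Y\max(|\ell_1x_g+\ell_2|,Y^{-2})$. The condition $|\ell_1x+\ell_2|\le r$ confines $x\in[0,1]$ to an interval of length $O(r)$. So each dyadic pair $(Y,r)$ contributes $O(Y^\delta)$, and the bound for $\ell g$ follows. For $\ell g^{-1}$ we use the first column $d(1,-y_g)^T$ of $g^{-1}$ and reverse the words. For a matrix we take its largest row.
\end{proof}

\section{The basic ideas of the proof}
As in \cite{BK,FK}, we apply the circle method to an ensemble of words which factors as a product, so that the denominator is a bilinear form. Near fractions with denominator $q\sim Q$, the bilinear argument saves $Q^{4\delta-3}$ in mean square. This equals $N^\sigma$ when $Q=N^{1/2}$, and to prove \eqref{exc} we need the saving $N^\sigma$ for every $Q$.

The bilinear argument uses up a part of the word of norm $Q^2$. The remaining part has norm $M=N/Q^2$ and must save $M^\sigma$. This calls for an explicit spectral gap, valid for all large moduli and for short words. The gaps of Gamburd \cite{G} and of Calder\'on and Magee \cite{CM} concern groups with $\delta>5/6$ and $\delta>4/5$ respectively. Like those authors, we use the multiplicity argument of Sarnak and Xue \cite{SX}. We apply it to a count of \emph{triples} of congruent matrices, which we obtain from the arithmetic input of Linnik's ergodic method (\S\S\ref{s-cong}--\ref{s-gap}).

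There is a second difficulty. After a long word has acted, the frequencies may cluster along rational lines, where the large sieve loses. In \S\ref{s-height} we show that they carry correspondingly little mass there.

\section{Congruent matrices}\label{s-cong}
Let $q\ge3$ and $X\ge2$. For $g,g'\in G$ with $g\equiv g'\pmod q$ put
$$k(g,g')=q^{-2}\det(g'-g)=q^{-2}(2-\tr g^{-1}g')\in\Z .$$
If both norms are at most $X$, then $|k(g,g')|\le\kappa:=8X^2/q^2$.

\begin{Le}\label{pairs}
There are $O(X^{2+\varepsilon}/q)$ congruent pairs $g\ne g'$ in $G$ of norm at most $X$ with $k(g,g')=0$.
\end{Le}
\begin{proof}
Write $g'-g=qm\,uw^T$, where $u,w$ are primitive column vectors and $0<|m|\le2X/(q\|u\|\|w\|)$. From $\det g'=1$ we get $w^Tg^{-1}u=0$. Hence $gw^\perp=\pm u$, where $w^\perp=(-w_2,w_1)^T$. For a fixed sign, two solutions $g\in G$ differ by an integer multiple of $uw^T$. So there are $O(X/(\|u\|\|w\|))$ of them. It remains to sum over $m$, $u$ and $w$.
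\end{proof}

We need the following result, which goes back to Venkov and Pall.

\begin{Th}[{\cite[Proposition 3.4 and Appendix A]{ELMV}}]\label{Pall}
Let $\Phi=ax^2+bxy+cy^2$ be a non-degenerate integral form, and let $f^2$ be the largest square dividing $\gcd(a,b,c)$. The isometric embeddings of $(\Z^2,\Phi)$ into $\Z^3$ with the form $x_2^2-4x_1x_3$ fall into $O_\varepsilon(f\max(|a|,|b|,|c|)^\varepsilon)$ orbits under the integral special orthogonal group, which is $PGL_2(\Z)$.
\end{Th}

\begin{Le}\label{triples}
Consider the triples $g\equiv g_1\equiv g_2\pmod q$ in $G$ of norm at most $X$ such that $k_i=k(g,g_i)\ne0$ for $i=1,2$, and such that the matrices $\gamma_i=g^{-1}g_i$ do not commute. Their number is $O(X^{6+\varepsilon}/q^6)$.
\end{Le}
\begin{proof}
We may assume that $\kappa\ge1$. Since $|\tr\gamma_1|\ge7$, there is $P\in SL_2(\rr)$ with
$$P^{-1}\gamma_1P={\rm diag}(\lambda,\lambda^{-1}),\qquad|\lambda|\asymp q^2|k_1| .$$
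Write $P^{-1}\gamma_2P=(m_{ij})$. If $m_{12}m_{21}=0$, then $\gamma_1$ and $\gamma_2$ share an eigenvector. By Galois conjugation they share both, and so commute. Hence $m_{12}m_{21}\ne0$.

\emph{Step 1: the number of conjugacy classes of pairs $(\gamma_1,\gamma_2)$.}
The integer matrices $Z_i=(\gamma_i-I)/q$ have determinant $k_i$ and trace $-qk_i$. Put $k_3=\det(Z_1-Z_2)=k(g_1,g_2)$. On $xZ_1+yZ_2$ the form $(\tr Z)^2-4\det Z$ equals
$$\Phi(x,y)=q^2(k_1x+k_2y)^2-4\bigl(k_1x^2+(k_1+k_2-k_3)xy+k_2y^2\bigr).$$
Conjugating by $P$, we also have
$$q^2\Phi(x,y)=\bigl((\lambda-\lambda^{-1})x+(m_{11}-m_{22})y\bigr)^2+4m_{12}m_{21}y^2 .$$
So $\Phi$ is non-degenerate. Its discriminant is an integer, whence
\begin{equation}\label{mlow}
|m_{12}m_{21}|\gg\lambda^{-2}\gg X^{-4}.
\end{equation}

The map $Z\mapsto(z_{21},z_{22}-z_{11},-z_{12})$ turns $(Z_1,Z_2)$ into an embedding as in Theorem \ref{Pall}, and conjugation into the action of $PGL_2(\Z)$. Together with the traces, this embedding determines $Z_1$ and $Z_2$. Thus given $k_1,k_2,k_3$ there are $O(fX^\varepsilon)$ classes under $G$.

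The number $f^2$ divides both
$$\Phi(k_2,-k_1)=-4k_1k_2k_3\quad\text{and}\quad k_2^2\Phi(1,0)-k_1^2\Phi(0,1)=4k_1k_2(k_1-k_2).$$
If both vanished, $\Phi$ would be a multiple of $(x+y)^2$. Hence $f\ll\kappa^{3/2}$.

Now fix $k_1$. As $f^2\mid k_1(q^2k_1-4)$, there are $O(X^\varepsilon)$ values of $f$. The condition $f^2\mid k_2(q^2k_2-4)$ has $O(1)$ solutions modulo each prime power, so it puts $k_2$ in $O(X^\varepsilon)$ classes modulo $f^2$. The middle coefficient of $\Phi$ then puts $k_3$ in at most four classes modulo $f^2$. So the number of conjugacy classes with a given $k_1$ is
\begin{equation}\label{classes}
\ll X^\varepsilon\max_{1\le f\ll\kappa^{3/2}}f(1+\kappa/f^2)^2\ll X^\varepsilon\kappa^2 .
\end{equation}

\emph{Step 2: the number of triples in one class.}
Fix $(\gamma_1,\gamma_2)$, and multiply $P$ by a diagonal matrix so that $|m_{12}|=|m_{21}|$. Every triple in this class has the form $(UV,U\gamma_1V,U\gamma_2V)$ with $U,V\in G$. Let $x_1,x_2$ be the columns of $UP$ and $y_1,y_2$ the rows of $P^{-1}V$. The triple is
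$$x_1y_1+x_2y_2,\qquad\lambda x_1y_1+\lambda^{-1}x_2y_2,\qquad\sum_{i,j}m_{ij}x_iy_j .$$
The first two matrices give
\begin{equation}\label{xy}
\|x_1\|\|y_1\|\ll X/|\lambda|,\qquad\|x_2\|\|y_2\|\ll X .
\end{equation}
The traces of $\gamma_2$ and $\gamma_1^{-1}\gamma_2$ are $O(X^2)$, so $m_{11},m_{22}\ll X^2$ and $m_{12}m_{21}\ll X^4$. The matrices $m_{12}x_1y_2$ and $m_{21}x_2y_1$ therefore have sum $O(X^3)$, and the product of their norms is $O(X^6)$. So each is $O(X^3)$. By \eqref{mlow}, $\|x_i\|\|y_j\|\ll X^5$ for all $i,j$. Also $\|x_1\|\|x_2\|\ge1/2$ and $\|y_1\|\|y_2\|\ge1/2$. Thus each of the four norms lies in one of $O(\log X)$ dyadic ranges. Fix such ranges, $\|x_i\|\asymp X_i$ and $\|y_i\|\asymp Y_i$.

Both rows of $U$ lie in a fixed centred parallelogram of area $O(X_1X_2)$. If it contains two independent integer vectors, then in a Minkowski reduced basis of $\Z^2$ it lies in a box $[-R_1,R_1]\times[-R_2,R_2]$ with $R_i\ge1$ and $R_1R_2\ll X_1X_2$. Choosing the diagonal entries and using the divisor bound, we find $O(X^\varepsilon X_1X_2)$ matrices $U$. In the same way there are $O(X^\varepsilon Y_1Y_2)$ matrices $V$. By \eqref{xy} the class contains
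$$\ll X^{2+\varepsilon}/|\lambda|\ll X^\varepsilon\kappa/|k_1|$$
triples. Multiplying by \eqref{classes} and summing over $k_1$ gives $O(X^\varepsilon\kappa^3)$.
\end{proof}

\section{A spectral gap}\label{s-gap}
The first lemma is classical.

\begin{Le}\label{dim}
An irreducible representation $\pi$ of level $q$ has dimension $\gg q^{1-\varepsilon}$.
\end{Le}
\begin{proof}
The representation is a tensor product over the prime powers $p^k\parallel q$. So it suffices to prove $\dim\pi\ge p^{k-1}(p-1)/4$ when $q=p^k$. Let $u=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. The conjugates of $u^{p^{k-1}}$ generate $G(p^{k-1})/G(p^k)$, so $\pi(u)$ has an eigenvalue $\zeta$ of order $p^k$. For every unit $s$, the matrices $u$ and $u^{s^2}$ are conjugate modulo $p^k$. Hence all the numbers $\zeta^{s^2}$ are eigenvalues.
\end{proof}

\begin{Th}\label{gap}
For every $X\ge2$ there is $q_1(X)$ with the following property. If $\pi$ is irreducible of level $q>q_1(X)$ and $|\alpha(g)|\le1$, then
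$$\Bigl\|\sum_{g\in\Gamma(X)}\alpha(g)\pi(g)\Bigr\|_{\rm op}\ll_\A X^{1+2\delta/3}\log X .$$
\end{Th}
\begin{proof}
Call the operator $E$ and put $\Lambda=\Lambda(X)$. Let $k$ be the largest integer for which $M=(2X)^{2k}$ satisfies $M^{3-\delta}\le q^3$. Then also $M^{2-2\delta}\le q$.

Let $\nu(h)$ count the representations $h=g_1^{-1}g_2\cdots g_{2k-1}^{-1}g_{2k}$ with $g_i\in\Gamma(X)$. It vanishes for $\|h\|>M$. Start from $\1_{h=I}\le\|h\|^{-\delta}$ and apply Lemma \ref{HC} once for each factor. This gives the first of the bounds
\begin{equation}\label{nu}
\nu(h)\le\Lambda^{2k}\|h\|^{-\delta},\qquad\sum_h\nu(h)^2\le\Lambda^{4k}.
\end{equation}
The second follows in the same way, because its left side counts representations of $I$ by $4k$ factors.

Plancherel's formula on $SL_2(\Z/q\Z)$, applied to $(E^*E)^k$, gives
$$\dim\pi\cdot\|E\|_{\rm op}^{4k}\le q^3\sum_{h\equiv h'\ ({\rm mod}\ q)}\nu(h)\nu(h').$$
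By Cauchy's inequality, at the cost of a factor $O(\log^2q)$ we may restrict $h$ and $h'$ to one range $Y/2\le\|h\|\le Y$ with $2\le Y\le2M$.

Let $n_0(h)$ and $n_1(h)$ count the $h'\ne h$ of norm at most $Y$ which are congruent to $h$ and have $k(h,h')=0$ and $k(h,h')\ne0$ respectively. Let $n_2(h)$ count the triples of Lemma \ref{triples} of norm at most $Y$ with $g=h$. The centralizer in $G$ of a hyperbolic element is cyclic up to sign, and has $O(\log Y)$ elements of norm at most $2Y^2$. Hence $n_1^2\le n_2+O(n_1\log Y)$, that is, $n_1\ll\log Y+n_2^{1/2}$.

The restricted sum is at most $\sum_h\nu^2(1+n_0+n_1)$. By \eqref{nu} and Lemmas \ref{pairs} and \ref{triples} this is
\begin{multline*}
\ll\log Y\sum\nu^2+(\max\nu)^2\sum n_0+(\max\nu)\Bigl(\sum\nu^2\sum n_2\Bigr)^{1/2}\\
\ll q^\varepsilon\Lambda^{4k}\Bigl(1+\frac{Y^{2-2\delta}}q+\frac{Y^{3-\delta}}{q^3}\Bigr)\ll q^\varepsilon\Lambda^{4k}.
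\end{multline*}
Lemma \ref{dim} now gives $\|E\|_{\rm op}^{4k}\ll_\varepsilon q^{2+\varepsilon}\Lambda^{4k}$. As $q\to\infty$ we have $k\to\infty$ and $q^{1/(2k)}\to(2X)^{1-\delta/3}$. Taking $\varepsilon=1/\log2X$, we get $\|E\|_{\rm op}\ll X^{1-\delta/3}\Lambda$ for all large $q$.
\end{proof}

\section{The pre-ensemble $\Xi$ and its transfer operator}
By Hensley's theorem and the pigeonhole principle, there are arbitrarily large $L$ for which some set $\Xi\subset\Gamma$ of words of equal length satisfies
$$L\le\|g\|\le2L\quad(g\in\Xi),\qquad|\Xi|\ge L^{2\delta-\ez}.$$
Fix such a set, with $L$ large in terms of $\A$ and $\ez$. The set $\Xi^m$ of $m$-fold products has $|\Xi|^m$ elements. By \eqref{mult} their norms lie in $[L^m,L^{(1+\ez)m}]$.

Let $\pi$ be a representation on a space $\HH$, let $t\in\rr$ and put $\tau=1+|t|$. For $\varphi\in C^1([0,1],\HH)$ and $m\ge0$ define
$$T_t^m\varphi(x)=\E_{g\in\Xi^m}\,j_g(x)^{it}\pi(g)^{-1}\varphi(gx),\qquad
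\|\varphi\|_t^2=\int_0^1\bigl(|\varphi|^2+\tau^{-2}|\varphi'|^2\bigr)dx .$$
By \eqref{mult}, $T_t^m$ is the $m$-th power of $T_t=T_t^1$. Differentiation gives
\begin{equation}\label{der}
\tau^{-1}(T_t^m\varphi)'(x)=\E_{g}\,\frac{it\,y_g}{\tau(1+y_gx)}\,j_g(x)^{it}\pi(g)^{-1}\varphi(gx)+r(x),
\end{equation}
where $r(x)=\tau^{-1}\E_g\,j_g(x)^{it-2}\pi(g)^{-1}\varphi'(gx)$. The intervals $g[0,1]$ do not overlap, so Cauchy's inequality and a change of variable give
\begin{equation}\label{rem}
\int_0^1|r|^2dx\le|\Xi|^{-m}L^{-2m}\|\varphi\|_t^2 .
\end{equation}

The next two lemmas treat large $t$. They give an elementary counterpart of the bound of Lax and Phillips \cite{LP}. The use of a norm depending on $t$ follows Dolgopyat \cite{D}.

\begin{Le}\label{orth}
Let $y_1<\dots<y_n$ be $\rho$-separated points of $[0,1]$, and suppose that $\lambda=|t|\rho\ge1$. Then for $\psi_j\in C^1([0,1],\HH)$
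$$\int_0^1\Bigl|\sum_j(1+y_jx)^{it}\psi_j(x)\Bigr|^2dx\ll\log2n\sum_j\int_0^1\bigl(|\psi_j|^2+\lambda^{-2}|\psi_j'|^2\bigr)dx,$$
with an absolute constant.
\end{Le}
\begin{proof}
Expand the square. For $j\ne k$ the phase has derivative $t(y_j-y_k)/((1+y_jx)(1+y_kx))$. Integrate by parts once, and estimate the boundary terms by $\sup|F|\le\int(|F|+|F'|)$. The $(j,k)$ term is then
$$\ll\frac1{|j-k|}\int_0^1(|\psi_j|+\lambda^{-1}|\psi_j'|)(|\psi_k|+\lambda^{-1}|\psi_k'|)\,dx .$$
Summation over $j$ and $k$ proves the lemma.
\end{proof}

\begin{Le}\label{larget}
If $|t|\ge t_0:=4L^2$, then $\|T_t\varphi\|_t^2\le L^{2-4\delta+3\ez}\|\varphi\|_t^2$ for every $\pi$.
\end{Le}
\begin{proof}
The points $y_g$, $g\in\Xi$, are $(4L^2)^{-1}$-separated. Apply Lemma \ref{orth} with $\lambda=|t|/(4L^2)$ and $\psi_g(x)=\|g\|^{it}\pi(g)^{-1}\varphi(gx)$. As the derivative of $gx$ is $\asymp L^{-2}$, we obtain
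$$\int_0^1|T_t\varphi|^2dx\le C|\Xi|^{-2}L^2(\log L)\|\varphi\|_t^2$$
with an absolute $C$. The same argument applies to the first term of \eqref{der}. The bound \eqref{rem} is smaller, because $|\Xi|\le4L^2$. Since $L$ is large, the lemma follows.
\end{proof}

\begin{Le}\label{freeze}
Let $P$ be an orthogonal projection in $\HH$. Suppose that $\|P\,\E_{g\in\Xi^m}\alpha(g)\pi(g)^{-1}\|_{\rm op}\le\beta$ whenever $|\alpha(g)|\le1$. Then
$$\|PT_t^m\varphi\|_t\ll(\tau\beta+L^{-m})\|\varphi\|_t .$$
\end{Le}
\begin{proof}
Substitute $\varphi(gx)=\varphi(0)+\int_0^1\1_{s\le gx}\varphi'(s)\,ds$. For each $x$ the hypothesis gives
$$|PT_t^m\varphi(x)|\le\beta\Bigl(|\varphi(0)|+\int_0^1|\varphi'|\Bigr)\ll\tau\beta\|\varphi\|_t .$$
The first term of \eqref{der} is treated in the same way, and the second by \eqref{rem}.
\end{proof}

\begin{Le}\label{decay}
There is an integer $q_0$, independent of $\pi$, with the following property. If the values of $\varphi$ are orthogonal to the $G(q_0)$-fixed vectors, then for all $t$ and $m$
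$$\|T_t^m\varphi\|_t^2\ll L^{(-\sigma+8\ez)m}\|\varphi\|_t^2 .$$
\end{Le}
\begin{proof}
For $|t|\ge t_0$ this follows from Lemma \ref{larget}. Let $|t|<t_0$. Take a large integer $m_0$, put $X=L^{(1+\ez)m_0}$, and let $q_0$ be divisible by every positive integer up to $q_1(X)$. Let $P$ project onto the orthogonal complement of the $G(q_0)$-fixed vectors. It commutes with $\pi$, and every irreducible constituent of its range has level greater than $q_1(X)$.

By Theorem \ref{gap}, after taking adjoints, Lemma \ref{freeze} applies with $m=m_0$ and $\beta\ll L^{(1-4\delta/3+3\ez)m_0}$. If $m_0$ is large enough, it gives
$$\|T_t^{m_0}\varphi\|_t^2\le L^{(2-8\delta/3+8\ez)m_0}\|\varphi\|_t^2 .$$
Here $2-8\delta/3=-4\sigma/3<-\sigma$. We iterate this, and bound the fewer than $m_0$ remaining steps by Lemma \ref{freeze} with $\beta=1$.
\end{proof}

From now on $q_0$ is fixed. We write $\xi=\xi^0+\xi^\perp$, where $\xi^0$ is the projection of $\xi$ onto the $G(q_0)$-fixed vectors.

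Let $X_q$ be the set of row vectors of order exactly $q$ in $(\mathbb{Q}/\Z)^2$. The group $G$ acts transitively on $X_q$, and $|X_q|\gg q^2$. Let $\HH_q$ be the space of functions of a column vector $v\in\Z^2$ with orthonormal basis $e(zv)$, $z\in X_q$. We call $z$ a \emph{frequency}. The action is $(\pi(g)^{-1}\xi)(v)=\xi(gv)$, and it sends the frequency $z$ to $zg$. Let $\LL_q\subset\HH_q$ be spanned by the functions
$$\xi_{a/q}(v)=e(av_2/q),\qquad(a,q)=1 .$$
We regard vectors of $\HH_q$ also as constant functions on $[0,1]$.

\begin{Le}\label{start}
If $\xi\in\LL_q$ and $L^{2(1+\ez)m}\le q\max(1,|t|)$, then
$$\|T_t^m\xi\|_t^2\ll(m+1)|\Xi|^{-m}|\xi|^2 .$$
\end{Le}
\begin{proof}
The frequencies of $\pi(g)^{-1}\xi$ are $au/q$, where $u$ is the bottom row of $g$. Divide $\Xi^m$ into classes of words whose bottom rows are proportional modulo $q$. Different classes give orthogonal contributions.

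Within a class the points $y_g$ are $\rho$-separated, where $\rho=qL^{-2(1+\ez)m}$. If $|t|<1$, then $\rho\ge1$ and each class has one element. Otherwise $|t|\rho\ge1$. We then apply Lemma \ref{orth} in each class, both to $T_t^m\xi$ and to \eqref{der}, where now $r=0$.
\end{proof}

\section{Heights of frequencies}\label{s-height}
For $z\in X_q$ the lattice $\Lambda_z=\Z\,qz+q\Z^2$ has index $q$ in $\Z^2$, and $\Lambda_{zg}=\Lambda_zg$. Let the \emph{height} $\hgt z$ be the least norm of a nonzero vector of $\Lambda_z$. Then $1\le\hgt z\le q^{1/2}$. Independent vectors $\ell,\ell'\in\Lambda_z$ satisfy
\begin{equation}\label{indep}
\|\ell\|\|\ell'\|\ge q/2 .
\end{equation}
Let $P_h$ be the projection of $\HH_q$ onto the frequencies of height at most $h$.

\begin{Le}\label{height}
\begin{enumerate}
\item Distinct points $z\in X_q$ and $z'\in X_{q'}$ are at distance at least $\hgt z/(qq')$ in $\rr^2/\Z^2$.
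\item If $u$ is primitive and $(a,q)=1$, then $\hgt(au/q)\ge\min(\|u\|,q/(2\|u\|))$.
\item For $h\ge1$ there are $O(qh^2\log2h)$ points of $X_q$ of height at most $h$.
\end{enumerate}
\end{Le}
\begin{proof}
For any lifts of $z,z'$, the vector $qq'(z-z')$ is a nonzero element of $\Lambda_z$. This proves the first statement. The second follows from \eqref{indep}, since $u\in\Lambda_{au/q}$. For the third, $\ell\in\Lambda_z$ implies $\det(\ell,qz)\equiv0\pmod q$, which has at most $q\gcd(\ell_1,\ell_2)$ solutions $z$. We sum this over $0<\|\ell\|\le h$.
\end{proof}

\begin{Le}\label{sieve}
Let $z$ run over the points of $\bigcup_{q\sim Q}X_q$ with $h/2<\hgt z\le h$, and put $y=1+Q^{1/2}/h$. Then
$$\sum_{\|v\|\le V}\Bigl|\sum_zc_ze(zv)\Bigr|^2\ll y\,(V+Q^{3/2})^2\sum_z|c_z|^2 .$$
\end{Le}
\begin{proof}
Three of these points are either collinear or span a triangle of area at least $1/(16Q^3)$. So those in a square of side $Q^{-3/2}/4$ are collinear, and by Lemma \ref{height} there are $O(y)$ of them. We may therefore split the points into $O(y)$ sets, each with spacing $\gg Q^{-3/2}$. To each set we apply the two-dimensional large sieve \cite{Hux}, whose constant for $\Delta$-spaced points is $O((V+\Delta^{-1})^2)$.
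\end{proof}

The next lemma compensates for the factor $y$.

\begin{Le}\label{low}
If $m\ge1$ and $4hL^{(1+\ez)m}\le q^{1/2}$, then for $\varphi$ with values in $\HH_q$
$$\|P_hT_t^m\varphi\|_t\ll\tau mL^{(-\delta+2\ez)m}\|\varphi\|_t .$$
\end{Le}
\begin{proof}
Put $X=L^{(1+\ez)m}$. Suppose that $z=z'g$ with $g\in\Xi^m$ and $\hgt z\le h$, and let $\ell$ be a shortest vector of $\Lambda_z$. Then $\ell g^{-1}$ is primitive in $\Lambda_{z'}$ and has norm at most $q^{1/2}/2$. By \eqref{indep} it is the shortest vector of $\Lambda_{z'}$, and is unique up to sign. Lemma \ref{HC} therefore gives, for $\hgt z\le h$ and for every $z'$,
$$\sum_{g\in\Xi^m}\hgt(zg^{-1})^{-\delta}\le\Lambda(X)(\hgt z)^{-\delta},\qquad
\sum_{\substack{g\in\Xi^m\\ \hgt(z'g)\le h}}\hgt(z'g)^{-\delta}\le\Lambda(X)(\hgt z')^{-\delta}.$$
By Schur's test with the weight $(\hgt z)^{-\delta}$, Lemma \ref{freeze} applies with $P=P_h$ and $\beta=\Lambda(X)|\Xi|^{-m}$.
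\end{proof}

\section{The ensemble $\Omega_N$}
Let $N$ be large and $J=\lfloor(1-2\ez)\log N/\log L\rfloor$. The elements of $\Xi^J$ have norms in $[N^{1-3\ez},N^{1-\ez}]$. Our ensemble is
$$\Omega_N=\Xi^Jw,$$
where $w$ is a single word which adjusts the size and the residue class. For $\gamma\in\Xi^J$ we write $v_\gamma$ for the second column of $\gamma w$, and $d=\|\gamma w\|$ for its second entry.

\begin{Le}\label{tail}
There is $x_*\in(0,1)$ with the following property. Let $\rho>0$ and let $w_0$ be a word. For every sufficiently large $s$ there is a word $w\equiv w_0\pmod{q_0}$ with $|x_w-x_*|\le\rho$ and $|\log\|w\|-s|\le\rho$.
\end{Le}
\begin{proof}
There are $p_1,p_2\in\Gamma$ whose larger eigenvalues $\lambda_1,\lambda_2$ are multiplicatively independent. Otherwise all eigenvalues would be units of one quadratic field, and $\Gamma(X)$ would have only $O(\log X)$ traces. Each trace belongs to $O(X^{1+\varepsilon})$ matrices, and this contradicts Hensley's theorem.

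Passing to powers, we may assume that $p_1\equiv p_2\equiv I\pmod{q_0}$. Take $w=p_1^ip_2^jw_0$. As $i,j\to\infty$, the point $x_w$ tends to the attracting fixed point $x_*$ of $p_1$. By the Perron--Frobenius theorem, $\log\|w\|-i\log\lambda_1-j\log\lambda_2$ tends to a finite limit. Since $\log\lambda_1/\log\lambda_2$ is irrational, the lemma follows.
\end{proof}

Fix a smooth even function $\Psi$ with $\1_{[-1,1]}\le\Psi\le\1_{[-2,2]}$, and put
$$H=N^{1-\eta},\qquad\Delta(s)=\int_\rr\Psi(H\omega)e(\omega s)\,d\omega .$$

\begin{Le}\label{arch}
There is $\rho>0$ with the following property. For every word $g_0$ and all large $N$ one can choose $w$ with $N^{\ez/2}\le\|w\|\le N^{4\ez}$ such that, for $N\le n\le(1+\rho)N$,
$$\mathfrak{J}(n):=\E_\gamma\,\1_{d\equiv\|g_0\|\ ({\rm mod}\ q_0)}\,\Delta(d-n)\gg\frac1{N\log N}.$$
\end{Le}
\begin{proof}
First let $w$ be arbitrary. Let $\mu$ be the distribution of $\log d$, restricted to the event $d\equiv\|g_0\|\pmod{q_0}$. Let $\xi$ be the indicator of $v_2\equiv\|g_0\|$, in the space of functions on $(\Z/q_0\Z)^2$. By Lemma \ref{larget}, for $|t|\ge t_0$,
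$$\int e^{its}d\mu(s)=\|w\|^{it}\,(T_t^J\xi)(x_w)\bigl(w(0,1)^T\bigr)\ll\tau N^{-1/3}.$$
Write $\hat k(t)=\int k(s)e^{-its}ds$. Fix a real Schwartz function $\chi$ with $\hat\chi=1$ on $[-t_0,t_0]$, and put $p=\mu*\chi$. For smooth compactly supported $k$ we get
\begin{equation}\label{smooth}
\int k\,d\mu=\int kp\,ds+O\Bigl(N^{-1/3}\int|\hat k(t)|\,\tau\,dt\Bigr).
\end{equation}

Let $\mathfrak m$ be the largest probability with which $\log\|\gamma\|$ lies in an interval of length $1$. Then $\mathfrak m\gg1/\log N$. By \eqref{mult}, every interval of length $1$ has $\mu$-measure at most $2\mathfrak m$. Hence $|p|,|p'|\le C_1\mathfrak m$, with $C_1\ge1$ independent of $w$, $g_0$ and $N$. Put $c_1=q_0^{-3}/2$ and $\rho=c_1/(108C_1)$.

By the pigeonhole principle, there are $s_0$ and a residue class $g_1$ such that
$$|\log j_\gamma(x_*)-s_0|\le\rho,\qquad\gamma\equiv g_1\pmod{q_0}$$
with probability at least $c_1\rho\mathfrak m$. Using Lemma \ref{tail}, choose $w\equiv g_1^{-1}g_0\pmod{q_0}$ with $|x_w-x_*|\le\rho$ and $|\log\|w\|+s_0-\log N|\le\rho$. This $w$ has the required size.

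The function $\log j_\gamma$ is $1$-Lipschitz. So by \eqref{mult} the $3\rho$-neighbourhood of $\log N$ has $\mu$-measure at least $c_1\rho\mathfrak m$. Apply \eqref{smooth} to a function $0\le k\le1$ which equals $1$ there and is supported in the $4\rho$-neighbourhood. It shows that $p\ge c_1\mathfrak m/9$ at some point of the latter. By the choice of $\rho$, we have $p\ge c_1\mathfrak m/18$ throughout the $2\rho$-neighbourhood.

Finally take $k(s)=n\Delta(e^s-n)$. Cutting it off smoothly to $|s-\log n|\le1$ changes $\int k\,d\mu$ by $O(N^{-10})$. After the cutoff,
$$\int k=1+O(N^{-\eta}),\qquad\int|k(s)||s-\log n|\,ds\ll N^{-\eta},\qquad\int|\hat k|\,\tau\,dt\lesssim1 .$$
Now \eqref{smooth} gives $n\mathfrak J(n)=p(\log n)+o(\mathfrak m)$, which proves the lemma.
\end{proof}

\part{Estimates of exponential sums and integrals}
From now on $w$ is as in Lemma \ref{arch}, so that $d=N^{1+O(\ez)}$. For a reduced fraction $a/q$ put
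$$S(\theta)=\E_\gamma\,e(\theta d),\qquad S^0_{a/q}(\omega)=\E_\gamma\,\xi^0_{a/q}(v_\gamma)e(\omega d).$$
Any decomposition $J=J_1+J_2$ gives a factorization $\gamma=\gamma_1\gamma_2$ with $\gamma_i\in\Xi^{J_i}$. Let $u$ be the bottom row of $\gamma_1$ and $v$ the second column of $\gamma_2w$. Then
$$d=uv=v_2\,j_{\gamma_1}(x_v),\qquad x_v=\frac{v_1}{v_2}\in\Bigl[\frac1{A+1},\frac{A+1}{A+2}\Bigr].$$
Distinct $\gamma_2$ give distinct $v$. Up to factors $N^{O(\ez)}$, the norm of $u$ is $L^{J_1}$, the norm of $v$ is $L^{J_2}$, and the number of vectors $v$ is $L^{2\delta J_2}$.

\section{Points close to a fraction}
\begin{Le}\label{near}
If $1\le Q\le N^{1/2}$ and $|\omega|\le2/H$, then
$$\sum_{q\sim Q}\sum_a\nolimits^*\bigl|S(a/q+\omega)-S^0_{a/q}(\omega)\bigr|^2\lesssim N^{-\sigma}.$$
\end{Le}
\begin{proof}
We have $|\omega d|\le N^{2\eta}$. So a smooth cutoff and Mellin inversion give $e(\omega d)=\int\psi(t)d^{it}dt$ on the ensemble, with $\int|\psi(t)|\tau^2dt\lesssim1$. By Minkowski's inequality and duality, it suffices to prove that
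\begin{equation}\label{goal}
|\Sigma|^2\lesssim\tau^4N^{-\sigma},\qquad\Sigma=\E_\gamma\,d^{it}\sum_{q\sim Q}\xi_q^\perp(v_\gamma),
\end{equation}
for every $t$ and all $\xi_q\in\LL_q$ with $\sum_q|\xi_q|^2=1$.

Put $M=N/Q^2$ and choose $J_2$ with $L^{J_2}\asymp Q^{3/2}$. Then $L^{J_1}=Q^{1/2}MN^{O(\ez)}$ and
$$\Sigma=\E_v\,v_2^{it}\sum_{q\sim Q}\varphi_q(x_v)(v),\qquad\varphi_q=T_t^{J_1}\xi_q^\perp .$$
Split the frequencies into the $O(\log N)$ ranges $h/2<\hgt z\le h$, where $h=1,2,4,\ldots$. Let $\Sigma_h$ be the part of $\Sigma$ from one range, and put $y=1+Q^{1/2}/h$. Apply Cauchy's inequality in $v$. Remove the dependence on $x_v$ by $|F(x_v)|^2\ll\int_0^1(|F|^2+|F'|^2)$, extend the sum over $v$ to a square, and use Lemma \ref{sieve}. This gives
$$|\Sigma_h|^2\lesssim\tau^2y\,Q^{3-3\delta}\sum_{q\sim Q}\|P_h\varphi_q\|_t^2 .$$
Since $Q^{3-4\delta}M^{-\sigma}=N^{-\sigma}$, the bound \eqref{goal} follows from
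\begin{equation}\label{claim}
\|P_h\varphi_q\|_t^2\lesssim\tau^2y^{-1}Q^{-\delta}M^{-\sigma}|\xi_q|^2 .
\end{equation}

\emph{Case 1: $y\le MN^\eta$.} Let $m_1,m_3$ be the largest integers with
$$L^{m_1}\le\max(1,Q^{1/2}N^{-\eta}),\qquad L^{m_3}\le\max(1,yN^{-2\eta}).$$
Then $m_2=J_1-m_1-m_3\ge0$ and $L^{m_2}=(M/y)N^{O(\eta)}$. The projection $\xi\mapsto\xi^\perp$ commutes with $T_t$, so $\|T_t^{m_1}\xi_q^\perp\|_t\le\|T_t^{m_1}\xi_q\|_t$. Apply Lemma \ref{start} to the first $m_1$ steps and Lemma \ref{decay} to the next $m_2$. If $m_3>0$, apply Lemma \ref{low} to the last $m_3$. We obtain
$$\|P_h\varphi_q\|_t^2\lesssim Q^{-\delta}\,(M/y)^{-\sigma}\,\tau^2y^{-2\delta}|\xi_q|^2 .$$
As $\sigma-2\delta=-3/2$, this implies \eqref{claim}.

\emph{Case 2: $y>MN^\eta$.} The frequencies of $T_t^{J_1}\xi_q$ have the form $au/q$. By Lemma \ref{height} their heights are at least $Q^{1/2}M^{-1}N^{-O(\ez)}>h$. Hence $P_h\varphi_q=-P_hT_t^{J_1}\xi_q^0$.

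The absolute values of the coefficients of $\xi_q$ sum to at most $q^{1/2}|\xi_q|$, and every $G(q_0)$-orbit in $X_q$ has $\gg q^2$ points. So every coefficient of $\xi_q^0$ is $O(q^{-3/2}|\xi_q|)$. The same is then true of $T_t^{J_1}\xi_q^0$ and of $\tau^{-1}(T_t^{J_1}\xi_q^0)'$. By the last part of Lemma \ref{height},
$$\|P_h\varphi_q\|_t^2\lesssim qh^2\cdot q^{-3}|\xi_q|^2\ll Q^{-1}y^{-2}|\xi_q|^2 .$$
Since $y>M\ge M^\sigma$, this also implies \eqref{claim}.
\end{proof}

\section{Points far from a fraction}
\begin{Le}\label{far}
If $Q\ge1$, $K\ge N^\eta$ and $C:=QK\le N^{1/2}$, then
$$\sum_{q\sim Q}\sum_a\nolimits^*\int_{K/N\le|\omega|\le2K/N}|S(a/q+\omega)|^2d\omega\lesssim N^{-1-\sigma}.$$
\end{Le}
\begin{proof}
By duality it suffices to prove $|\Sigma|^2\lesssim N^{-1-\sigma}$, where
$$\Sigma=\E_\gamma\sum_{q,a}e(ad/q)f_{a/q}(d),\qquad f_{a/q}(s)=\int F_{a/q}(\omega)e(\omega s)\,d\omega .$$
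Here the functions $F_{a/q}$ are supported in $K/N\le|\omega|\le2K/N$, and $\sum\int|F_{a/q}|^2=1$.

Put $U=(N/C)^{1/2}N^{-\eta}$ and $V=N/U$, and choose $J_1$ with $L^{J_1}\asymp U$. Then
$$\Sigma=\E_v\sum_ze(zv)B_z(v),\qquad B_z(v)=\E_u\sum_{q,a:\ au/q=z}f_{a/q}(uv).$$
Each $B_z$ is a superposition of the waves $e(\omega uv)$, and $\|\omega u\|\le(K/V)N^{O(\ez)}$. By Lemma \ref{height}, the distance between two distinct $z$ which occur is at least
$$N^{-O(\ez)}\min\Bigl(\frac U{Q^2},\frac1{QU}\Bigr)=N^{-O(\ez)}\frac KV\min\Bigl(\frac N{Q^2K},N^{2\eta}\Bigr)\ge\frac KVN^{\eta-O(\ez)}.$$

Let $W(v)=W_1(v_1/v_2)W_2(\log v_2)$ be a smooth function with $0\le W\le1$ which equals $1$ at all our vectors $v$. We take it supported where $0<v_1<v_2=VN^{O(\ez)}$, with $W_1,W_2$ having bounded derivatives. The derivatives of $W$ of order $j$ are then $\ll_j(N^{O(\ez)}/V)^j$.

Apply Cauchy's inequality, extend the sum to $v\in\Z^2$ with the weight $W$, and use Poisson summation. By the spacing above, the terms $z\ne z'$ are negligible. For $z=z'$ only the zero frequency matters, because $K/V\le N^{-1/4}$. Hence
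\begin{equation}\label{poisson}
|\Sigma|^2\lesssim V^{-2\delta}\int_{\rr^2}W(v)\sum_z|B_z(v)|^2dv+N^{-10}.
\end{equation}

Multiply each $f_{a/q}(s)$ by a cutoff which equals $1$ at all values $uv$ in \eqref{poisson}, is supported where $s=N^{1+O(\ez)}$, and has bounded derivatives in $\log s$. Write the product as $\int\tilde f_{a/q}(t)s^{it}dt$, and put $\xi_q(t)=\sum_a^*\tilde f_{a/q}(t)\xi_{a/q}\in\LL_q$. By Plancherel's theorem,
$$\sum_q\int|\xi_q(t)|^2dt\lesssim N^{-1}.$$
For $v=r(x,1)^T$ in the support of $W$, the numbers $B_z(v)$, $z\in X_q$, are the coefficients of $\int r^{it}(T_t^{J_1}\xi_q(t))(x)\,dt$. Plancherel's theorem in $\log r$ turns \eqref{poisson} into
$$|\Sigma|^2\lesssim V^{2-2\delta}\sum_q\int_\rr\int_0^1\bigl|(T_t^{J_1}\xi_q(t))(x)\bigr|^2dx\,dt+N^{-10}.$$

On the support of the cutoff we have $|\omega s|\ge KN^{-O(\ez)}$. So for $|t|\le KN^{-\eta/2}$, repeated integration by parts gives $\tilde f_{a/q}(t)\ll N^{-100}$. These $t$ are negligible.

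For the other $t$ we have $|t|\ge t_0$. Let $m_1$ be the largest integer with $L^{m_1}\le\max(1,C^{1/2}N^{-2\eta})$. Then $m_1\le J_1$, because $C\le N^{1/2}$. Lemma \ref{start} for the first $m_1$ steps and Lemma \ref{larget} for the rest give
$$\|T_t^{J_1}\xi_q(t)\|_t^2\lesssim C^{-\delta}(N/C^2)^{1-2\delta}|\xi_q(t)|^2 .$$
Altogether
$$N|\Sigma|^2\lesssim(NC)^{1-\delta}C^{-\delta}(N/C^2)^{1-2\delta}=N^{2-3\delta}C^{2\delta-1}\le N^{-\sigma}.\qedhere$$
\end{proof}

\section{The main term and the mean square}
Put $Q_0=N^{1/4}$, and define a function on $\rr/\Z$ by
$$S^0(\theta)=\sum_{q\le Q_0}\sum_a\nolimits^*\,S^0_{a/q}(\omega)\Psi(H\omega),\qquad\omega\equiv\theta-a/q\ ({\rm mod}\ 1),\quad|\omega|\le1/2 .$$
The terms have disjoint supports, which we call the major arcs. Let
$$R(n)=\int_0^1S(\theta)e(-n\theta)\,d\theta,\qquad R^0(n)=\int_0^1S^0(\theta)e(-n\theta)\,d\theta .$$
Thus $R(n)$ is the proportion of elements of $\Omega_N$ with norm $n$.

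\begin{Le}\label{mainterm}
One has $S^0_{a/q}(\omega)\ll q^{-2}$. If $N\le n\le(1+\rho)N$ and $n\equiv\|g_0\|\pmod{q_0}$, then $|R^0(n)|\gg1/(N\log^2N)$.
\end{Le}
\begin{proof}
Let $v$ be primitive. Its $G(q_0)$-orbit modulo $q$ consists of the primitive vectors congruent to $v$ modulo $(q,q_0)$, and $\xi^0_{a/q}(v)$ is the average of $\xi_{a/q}$ over this orbit. By the Chinese remainder theorem the average vanishes unless
$$\frac aq\equiv\frac{a'}{q_0}+\frac{a''}r\pmod1,\qquad(r,a''q_0)=1 .$$
In that case it equals $e(a'v_2/q_0)\,\mu(r)\prod_{p\mid r}(p^2-1)^{-1}$, where $\mu$ is now the M\"obius function. This proves the first statement.

Next, $R^0(n)=\E_\gamma\,\Delta(d-n)\sum_{q\le Q_0}\sum_a^*\xi^0_{a/q}(v_\gamma)e(-an/q)$. The sum over $a''$ is the Ramanujan sum $c_r(n)$, and $|c_r(n)|\le(r,n)$. So extending the sum to all $q$ changes it by $O(N^\varepsilon/Q_0)$. The sum over $a'$ then detects the congruence $d\equiv n\pmod{q_0}$. Since $\Delta\ll1/H$, we get
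$$R^0(n)=q_0\,\mathfrak J(n)\prod_{p\nmid q_0}\Bigl(1-\frac{c_p(n)}{p^2-1}\Bigr)+O\Bigl(\frac{N^\varepsilon}{Q_0H}\Bigr).$$
The product is at least $\prod_{p\mid n}p/(p+1)\gg1/\log N$. It remains to use Lemma \ref{arch}.
\end{proof}

\begin{Le}\label{L2}
One has $\displaystyle\int_0^1|S(\theta)-S^0(\theta)|^2d\theta\lesssim N^{-1-\sigma}$.
\end{Le}
\begin{proof}
By Dirichlet's theorem, $\theta=a/q+\omega$ with $q\le N^{1/2}$ and $|\omega|\le1/(qN^{1/2})$. On a major arc we take $a/q$ to be its centre. In all cases
\begin{multline*}
|S(\theta)-S^0(\theta)|\le|S(\theta)-S^0_{a/q}(\omega)|\,\1_{|\omega|\le2/H}+|S(\theta)|\,\1_{|\omega|>1/H}\\
+|S^0_{a/q}(\omega)|\,\1_{q>Q_0,\ |\omega|\le1/H}.
\end{multline*}
Divide $q$ and $|\omega|$ into dyadic ranges. The first two terms then contribute $\lesssim N^{-1-\sigma}$, by Lemmas \ref{near} and \ref{far} respectively. By Lemma \ref{mainterm} the third contributes $\ll H^{-1}\sum_{q>Q_0}q^{-3}\lesssim N^{-3/2}$. This suffices because $\sigma<1/2$.
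\end{proof}

\section{The proof of Theorem \ref{main}}
Fix a word $g_0$. By Parseval's identity and Lemma \ref{L2},
$$\sum_n|R(n)-R^0(n)|^2\lesssim N^{-1-\sigma}.$$
Consider the integers $n\in[N,(1+\rho)N]$ with $n\equiv\|g_0\|\pmod{q_0}$. By Lemma \ref{mainterm}, all but $O(N^{1-\sigma+O(\eta)})$ of them satisfy $R(n)\gg1/(N\log^2N)$. Each such $n$ is the denominator of
$$R(n)|\Xi|^J\gg N^{2\delta-1-O(\eta)}$$
distinct fractions $x_{\gamma w}$.

Sum over a geometric progression of values of $N$. We see that $\D_\A$ contains almost all of a residue class modulo $q_0$, so $\#\D_\A(N)\gg N$. Moreover, every admissible integer is congruent modulo $q_0$ to $\|g_0\|$ for one of at most $q_0$ fixed words $g_0$. Hence the number of exceptional admissible $n\le N$ is $O(N^{1-\sigma+O(\eta)})$. Since $1-\sigma=5/2-2\delta$ and $\eta$ is arbitrarily small, the theorem is proved. \qed

\end{document}
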